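\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}

\newcommand{\zo}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\guess}{\operatorname{guess}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle#1|}
\newcommand{\eps}{\varepsilon}

\title{The Quantum Communication Complexity of AC$^0$ is Maximal,\\
Even at Polynomial Approximate Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

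\begin{document}
\maketitle

\begin{abstract}
With prior entanglement, two parties can compute any function of their $n$-bit inputs by exchanging $\lceil n/2\rceil$ qubits. We exhibit a polynomial-size circuit of depth four for which $n/2-o(n)$ qubits are necessary. This determines the quantum communication complexity of AC$^0$ up to lower-order terms. The best previous lower bound was $\Omega(n^{1-\delta})$ for every constant $\delta>0$, due to Bun and Thaler (FOCS 2017) and, for DNFs, to Sherstov (STOC 2022).

Those bounds come from approximate degree, by way of approximate rank. We show that this route can miss the truth by the largest possible margin. For every constant $\delta>0$, we give an AC$^0$ function whose approximate rank is polynomial in $n$, and which nonetheless requires $(1/2-\delta)n$ qubits. We obtain:
\begin{itemize}
\item An optimal refutation, $O(\log n)$ versus $\Omega(n)$, of both the randomized and the quantum log-approximate-rank conjectures, by a function in AC$^0$. The previous counterexample gave lower bounds of $\Omega(n^{1/2})$ and $\Omega(n^{1/6})$, respectively.
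\item An optimal separation, $O(\log n)$ versus $n/2-o(n)$, between nondeterministic and quantum communication, again within AC$^0$.
\end{itemize}
We do not settle whether the approximate degree of AC$^0$ is linear.
\end{abstract}

\section{Introduction}

The $\eps$-error quantum communication complexity of $F\colon\zo^n\times\zo^n\to\zo$, denoted $Q^*_\eps(F)$, is the number of qubits that Alice and Bob must exchange in order to compute $F(x,y)$ with error at most $\eps$. Alice holds $x$, Bob holds $y$, and they may share any entangled state in advance. Superdense coding \cite{BW} lets Alice send her whole input in $\lceil n/2\rceil$ qubits, so $Q^*_\eps(F)\le\lceil n/2\rceil$ for every $F$.

The main tool for bounding $Q^*$ from below is the \emph{approximate rank} $\rank_{1/3}(F)$. This is the least rank of a real matrix within $1/3$ of $[F(x,y)]_{x,y}$ in every entry. Its logarithm is a lower bound on $Q^*_{1/3}(F)$, up to a constant factor and an additive $O(\log n)$ \cite{BdW,LSapprox}. Lower bounds on approximate rank are in turn obtained from lower bounds on approximate degree \cite{Raz,patmat}. This connection is one of the principal reasons for studying the approximate degree of AC$^0$, the class of polynomial-size circuits of constant depth. Bun and Thaler \cite{BT} proved that AC$^0$ contains functions of approximate degree $\Omega(n^{1-\delta})$, and their first application was the same bound on its quantum communication complexity. This leaves the following question.

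\begin{problem}\label{prob:linear}
Does some function in AC$^0$ require $\Omega(n)$ qubits of communication?
\end{problem}

The expected way to answer Problem~\ref{prob:linear} is to find an AC$^0$ function of approximate degree $\Omega(n)$, which is the open problem at the center of \cite{BT}. We have not been able to find one, and that problem remains open. Instead we answer Problem~\ref{prob:linear} directly, and with the optimal leading constant. We then show that the hard function can be chosen to have polynomial approximate rank. For such a function, no argument that passes through approximate rank can give more than a logarithmic bound.

\medskip\noindent\textbf{Applications.}
Our results have two further consequences, stated formally in Section~\ref{sec:apps}.
\begin{itemize}
\item Randomized and quantum communication complexity can be linear while the logarithm of the approximate rank is $O(\log n)$. Neither bound can be improved by more than a constant factor.
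\item A function in AC$^0$ with nondeterministic communication complexity $O(\log n)$ can require $n/2-o(n)$ qubits.
\end{itemize}

\subsection{Prior Work}

\subsubsection{Lower Bounds via Approximate Degree}
Razborov \cite{Raz} proved that set disjointness requires $\Omega(\sqrt n)$ qubits. Sherstov's pattern matrix method \cite{patmat} turns any approximate degree lower bound into a quantum communication lower bound. Applied to Element Distinctness \cite{AS}, it gives $\tilde\Omega(n^{2/3})$ for a function in AC$^0$. Bun and Thaler \cite{BT} raised this to $\Omega(n^{1-\delta})$, with circuit depth growing as $\delta$ shrinks. Sherstov and Wu \cite{SW} extended the bound to unbounded error. Sherstov \cite{dnf} obtained $\Omega(n^{1-\delta})$ for DNFs, at the price of a size exponent that grows as $\delta$ shrinks. Each of these bounded-error results is a lower bound on the logarithm of the approximate rank.

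\subsubsection{Lower Bounds Beyond Approximate Rank}
Lee and Shraibman \cite{LSsurvey} conjectured that the randomized and quantum communication complexities of a total function are polylogarithmic in its approximate rank. Chattopadhyay, Mande, and Sherif \cite{CMS} refuted the randomized conjecture with the sink function. This function is an OR of mutually exclusive equality tests, has polynomial approximate rank, and requires $\Omega(\sqrt n)$ bits. Anshu, Boddu, and Touchette \cite{ABT} and Sinha and de Wolf \cite{SdW} showed that it also requires $\Omega(n^{1/6})$ qubits. Chattopadhyay, Garg, and Sherif \cite{CGS} proposed functions built from subspace designs as candidates for a linear lower bound. They proved such a bound for randomized parity decision trees and conjectured it for communication.

\subsubsection{Additional Prior Work}
We use randomness extractors that are secure against quantum side information. K\"onig and Terhal \cite{KT} treated the case of one output bit. De and Vidick \cite{DV} and De, Portmann, Vidick, and Renner \cite{DPVR} analyzed Trevisan's extractor \cite{Tre,NW,RRV}, including versions in which each output bit is a parity of few input bits. Ben-Aroya and Ta-Shma \cite{BATS} obtained long outputs from a logarithmic seed by using one extractor to seed another, following the block-source approach of Nisan and Zuckerman \cite{NZ}. K\"onig and Renner \cite{KR} showed that sampling preserves min-entropy against quantum side information. The combination of sampling and block sources in the quantum setting is also considered in \cite{CCVW}. Classical extractors in AC$^0$ are studied in \cite{GVW,CL}. Our constructions are assembled from these ideas. We need several properties to hold at once, so we prove everything that we use.

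\subsection{Our Results and Techniques}

Both of our main theorems hold even for protocols that beat a random guess by only $1/n$.

\begin{theorem}\label{thm:one}
There is a function $F\colon\zo^n\times\zo^n\to\zo$, computed by a polynomial-size circuit of depth $4$, such that
\[Q^*_{1/2-1/n}(F)\ \ge\ \frac n2-O\!\left(\frac{n\log\log n}{\log n}\right).\]
For every constant $\delta>0$, a polynomial-size circuit of depth $3$ achieves the bound $(1/2-\delta)n$.
\end{theorem}

\begin{theorem}\label{thm:two}
For every constant $\delta>0$, there is a function $F\colon\zo^n\times\zo^n\to\zo$ in AC$^0$ such that
\[\rank_{1/3}(F)\le n^{O(1)}\qquad\text{and}\qquad Q^*_{1/2-1/n}(F)\ge(1/2-\delta)n.\]
The depth of the circuit does not depend on $\delta$.
\end{theorem}

The circuits are obtained by the probabilistic method, using polynomially many random bits.

\subsubsection{The Construction}
Like the sink function, our functions are essentially of the form
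\[F(x,y)=\bigvee_{j\in J}\,[\,h_j(x)=h_j(y)\,]\]
for polynomially many hash functions $h_j$. Every output bit of $h_j$ is a parity of polylogarithmically many input bits, which keeps $F$ in AC$^0$. The outputs are long enough that a random pair $(x,y)$ almost never passes any test.

For the sink function, a short protocol reveals only a small amount about the typical test. However, a round-by-round analysis of a quantum protocol loses a factor polynomial in the number of rounds, and this loss weakens the final bound. We choose the $h_j$ to form an extractor. Then even a protocol with nearly $n/2$ qubits reveals only $n^{-\Omega(1)}$ about the typical test, with an exponent of our choosing. The round-by-round loss no longer matters.

Small approximate rank requires that only a constant number of tests can pass at once. The hash values must then be $\Omega(n)$ bits long, while $J$ stays of polynomial size. To arrange this, $h_j$ first extracts $O(\log^2n)$ bits from $x$. It then uses these bits as the seed of a second extractor, applied to a sampled part of $x$.

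\subsubsection{The Analysis}
The proof has two stages. In the first stage (Section~\ref{sec:stage1}), we show that if the $h_j$ form a quantum-proof extractor, then a protocol cannot tell independent inputs from inputs that agree under a random $h_j$. The argument is a quantum cut-and-paste argument in the style of \cite{JRS,ABT,SdW}. In the second stage (Sections~\ref{sec:short} and~\ref{sec:long}), we build the extractors. The main technical step is a sampling lemma that tolerates both quantum side information and a linear amount of classical advice. We prove it by making several guessing measurements in succession on a single copy of the side information.

\subsection{Paper Organization}
Section~\ref{sec:prelims} fixes notation. Section~\ref{sec:stage1} reduces communication lower bounds to extractors. Section~\ref{sec:short} proves Theorem~\ref{thm:one}, and Section~\ref{sec:long} proves Theorem~\ref{thm:two}. Section~\ref{sec:apps} gives the applications, and Section~\ref{sec:future} lists open questions.

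\section{Preliminaries}\label{sec:prelims}

Logarithms are in base $2$, and $n$ is assumed to be sufficiently large. We identify $\zo^n$ with $\F_2^n$. We write $|z|$ for the Hamming weight of $z$, and $z_A$ for its restriction to $A\subseteq[n]$. Let $\Vol(\theta)=\sum_{i\le\theta}\binom ni$. For $\theta\le n/2$ we have $\Vol(\theta)\le2^{n\Ent(\theta/n)}$, where $\Ent$ is the binary entropy function. Throughout the paper,
\[\beta=n^{-14},\qquad \tau=\lceil30\log n\rceil.\]

\medskip\noindent\textbf{Circuits.}
For constant $k$, the parity of $O(\log^kn)$ bits has circuits of size $n^{O(1)}$ and depth $O(k)$. For $k=1$, a CNF suffices. For $k=2$, an AND--OR--AND circuit suffices: write the parity as a CNF in the parities of $O(\log n)$ groups of $\log n$ bits, and write each group parity and its negation as a DNF.

\medskip\noindent\textbf{Protocols.}
A $q$-qubit protocol starts from a finite-dimensional pure state that is shared by Alice and Bob and is independent of their inputs. In each of $q$ steps, a party who is fixed in advance applies a unitary to its own registers and hands one qubit to the other party. The unitary may depend on that party's input. At the end, Bob makes a two-outcome measurement, which may depend on $y$. We write $p(x,y)$ for the probability that he accepts.

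\medskip\noindent\textbf{Distances.}
We use three standard facts; see \cite{Wat}. First, quantum channels do not increase the trace norm $\|\cdot\|_1$ of a Hermitian operator. Second, for unit vectors $\phi,\psi$, the probability of any measurement outcome differs by at most $\|\phi-\psi\|$. The third fact combines Uhlmann's theorem with the Fuchs--van de Graaf inequality.

\begin{lemma}\label{lem:uhlmann}
Let $\phi,\psi$ be unit vectors on registers $\mathcal A\otimes\mathcal B$, with reduced states $\phi_{\mathcal B},\psi_{\mathcal B}$. There is a unitary $W$ on $\mathcal A$ such that $\|\phi-W\psi\|\le\|\phi_{\mathcal B}-\psi_{\mathcal B}\|_1^{1/2}$.
\end{lemma}

\subsection{Ensembles and Extractors}
An \emph{ensemble} $\rho=(\rho_x)_{x\in\zo^n}$ is a family of density operators on a common finite-dimensional space. We think of $\rho_x$ as side information about a uniformly random $x$, and we write $\bar\rho=\E_x\rho_x$. The ensemble is \emph{$\Delta$-bounded} if there is a density operator $\sigma$ with $\rho_x\preceq2^\Delta\sigma$ for all $x$.

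For a function $\alpha\colon\zo^n\to\zo^b$, let $\rho[\alpha]$ be the ensemble $\rho_x\otimes\proj{\alpha(x)}$. We call $\alpha$ a $b$-bit \emph{advice function}. If $\rho$ is $\Delta$-bounded, then $\rho[\alpha]$ is $(\Delta+b)$-bounded, as witnessed by $\sigma\otimes I/2^b$.

\begin{definition}
For $h\colon\zo^n\to\mathcal U$, let
\[\dist(h;\rho)=\frac12\left\|\E_x\Big[\proj{h(x)}\otimes\rho_x\Big]-\frac{I_{\mathcal U}}{|\mathcal U|}\otimes\bar\rho\right\|_1.\]
A family $(h_j)_{j\in J}$ is a \emph{$(\Delta,\eta)$-extractor} if $\E_{j\in J}\dist(h_j;\rho)\le\eta$ for every $\Delta$-bounded ensemble $\rho$.
\end{definition}

Finally, let $\nu_h$ be the distribution of $(x,y)$ in which $x$ is uniform and $y$ is uniform in $h^{-1}(h(x))$.

\section{Connecting Protocols and Extractors}\label{sec:stage1}

This section carries out the first stage of the proof.

\begin{theorem}\label{thm:reduction}
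Let $(h_j)_{j\in J}$ be a $(2q,\eta)$-extractor. The acceptance probability $p$ of any $q$-qubit protocol satisfies
\[\E_{j\in J}\left|\E_{(x,y)\sim\nu_{h_j}}p(x,y)-\E_{x,y}p(x,y)\right|\le8q\sqrt\eta,\]
where the last expectation is over independent uniform $x$ and $y$.
\end{theorem}

\subsection{What Each Party Knows}
We run the protocol coherently. Alice keeps her input in a register $X$ and Bob keeps his in a register $Y$. These registers are used only as controls and are never sent. For nonempty $S,T\subseteq\zo^n$, let $\Psi^t_{S,T}$ be the global state after $t$ steps when $X$ and $Y$ start in the uniform superpositions over $S$ and $T$. We write $*$ for $\zo^n$, and $\Psi^t$ for $\Psi^t_{*,*}$.

Let $\rho^t_x$ be the reduced state of $\Psi^t_{\{x\},*}$ on Bob's registers, including $Y$. Since Alice keeps $X$, Bob's reduced state in $\Psi^t_{S,*}$ is $\E_{x\in S}\rho^t_x$. The following bound is standard (cf.\ \cite{NS}).

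\begin{lemma}\label{lem:bounded}
The ensemble $\rho^t$ is $2t$-bounded. So is the analogous ensemble describing Alice's registers as a function of $y$.
\end{lemma}
\begin{proof}
The state $\rho^0_x$ does not depend on $x$. Suppose that $\rho^{t-1}_x\preceq2^\Delta\sigma$ for all $x$. If Bob acts in step $t$, then $\rho_x^t$ is the image of $\rho_x^{t-1}$ under a channel that does not depend on $x$, and we apply the same channel to $\sigma$. If Alice acts, then tracing the new qubit out of $\rho^t_x$ gives $\rho^{t-1}_x$. Summing over the four Pauli operators $P$ on that qubit,
\[\rho_x^t\ \preceq\ \sum_PP\rho_x^tP\ =\ 4\,\rho^{t-1}_x\otimes\frac I2\ \preceq\ 2^{\Delta+2}\,\sigma\otimes\frac I2.\]
The statement for Alice follows by symmetry.
\end{proof}

\subsection{The Round-by-Round Argument}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Fix $h=h_j$, with range contained in $\mathcal U$, and let $\mu(u)=\Pr_x[h(x)=u]$. In subscripts we write $u$ for the set $h^{-1}(u)$, and we consider only values with $\mu(u)>0$.

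Lemma~\ref{lem:uhlmann} gives a unitary $A^t_u$ on the registers that Alice holds after step $t$, such that
\[a^t_u:=\|\Psi^t_{u,*}-A^t_u\Psi^t\|\le\Big\|\E_{x\in h^{-1}(u)}\rho^t_x-\bar\rho^t\Big\|_1^{1/2}.\]
Define $B^t_v$ on Bob's registers, and $b^t_v=\|\Psi^t_{*,v}-B^t_v\Psi^t\|$, in the same way. For $t=0$ we take $A^0_u$ to act on $X$ alone and $B^0_v$ on $Y$ alone, with $a^0_u=b^0_v=0$.

By the triangle inequality,
\[\sum_u\mu(u)\Big\|\E_{x\in h^{-1}(u)}\rho^t_x-\bar\rho^t\Big\|_1\le2\dist(h;\rho^t)+\sum_{u\in\mathcal U}\Big|\mu(u)-\frac1{|\mathcal U|}\Big|\le4\dist(h;\rho^t).\]
Lemma~\ref{lem:bounded} and Jensen's inequality now give, for every $t\le q$,
\begin{equation}\label{eq:ab}
\E_j\E_{u\sim\mu}a^t_u\le2\sqrt\eta,\qquad\E_j\E_{u\sim\mu}b^t_u\le2\sqrt\eta.
\end{equation}

Let $\xi^t_{u,v}=\|\Psi^t_{u,v}-A^t_uB^t_v\Psi^t\|$, so that $\xi^0_{u,v}=0$. We claim that for \emph{every} pair $u,v$,
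\begin{equation}\label{eq:step}
\xi^t_{u,v}\le\xi^{t-1}_{u,v}+a^{t-1}_u+a^t_u+b^{t-1}_v+b^t_v.
\end{equation}
By symmetry, suppose that Alice acts in step $t$, applying the unitary $U$ (controlled on $X$). The operator $B^{t-1}_v$ commutes with $U$, with $A^{t-1}_u$, and with $A^t_u$, because it acts on different registers. In the following chain, each approximation has the error shown on its right:
\begin{align*}
\Psi^t_{u,v}=U\Psi^{t-1}_{u,v}
&\approx UA^{t-1}_uB^{t-1}_v\Psi^{t-1}=B^{t-1}_vUA^{t-1}_u\Psi^{t-1}&&(\xi^{t-1}_{u,v})\\
&\approx B^{t-1}_vU\Psi^{t-1}_{u,*}=B^{t-1}_v\Psi^t_{u,*}&&(a^{t-1}_u)\\
&\approx B^{t-1}_vA^t_u\Psi^t=A^t_uUB^{t-1}_v\Psi^{t-1}&&(a^t_u)\\
&\approx A^t_uU\Psi^{t-1}_{*,v}=A^t_u\Psi^t_{*,v}&&(b^{t-1}_v)\\
&\approx A^t_uB^t_v\Psi^t&&(b^t_v).
\end{align*}
This proves \eqref{eq:step}.

Let $p_{S,T}=\E_{x\in S,y\in T}p(x,y)$, which is the probability that Bob accepts in the state $\Psi^q_{S,T}$. His measurement is unaffected by $A^q_u$. Hence
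\[|p_{u,v}-p_{*,v}|\le\xi^q_{u,v}+b^q_v\le2\sum_{t=1}^q(a^t_u+b^t_v).\]
Set $v=u$ and average over $u\sim\mu$. The average of $p_{u,u}$ is $\E_{\nu_h}p$, and the average of $p_{*,u}$ is $\E_{x,y}p$. Averaging over $j$ and applying \eqref{eq:ab} completes the proof.
\end{proof}

We will use Theorem~\ref{thm:reduction} in the following form.

\begin{corollary}\label{cor:reduction}
Let $(h_j)_{j\in J}$ be a $(\Delta,2n^{-6})$-extractor, where $\Delta\le n$. Suppose that
\[\Pr_{x,y}[F(x,y)=1]\le\frac1{2n}\qquad\text{and}\qquad\Pr_{(x,y)\sim\nu_{h_j}}[F(x,y)=0]\le\frac1{2n}\ \text{ for all }j.\]
Then $Q^*_{1/2-1/n}(F)>\Delta/2$.
\end{corollary}
\begin{proof}
A protocol with error $1/2-1/n$ has $\E_{x,y}p\le\frac12-\frac1{2n}$, and $\E_{\nu_{h_j}}p\ge\frac12+\frac1{2n}$ for all $j$. If it uses $q\le\Delta/2$ qubits, then Theorem~\ref{thm:reduction} gives $1/n\le4\sqrt2\,n^{-2}$, a contradiction.
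\end{proof}

\section{Local Extractors with Short Outputs}\label{sec:short}

Theorem~\ref{thm:one} follows from Corollary~\ref{cor:reduction} and the next proposition.

\begin{proposition}\label{prop:short}
Let $d=120\tau$, let $1\le\ell\le\log^3n$, and let $n/\log n\le\theta\le n/4$. There are linear maps $S_c\colon\F_2^n\to\F_2^\ell$, for $c\in\zo^d$, with the following properties.
\begin{enumerate}
\item[(a)] Every row of every $S_c$ has weight at most $\lceil15n\log(n)/\theta\rceil$.
\item[(b)] The family $(S_c)$ is a $(\Delta,n^{-6})$-extractor for $\Delta=n-n\Ent(\theta/n)-2\sqrt n$.
\item[(c)] $\sum_c\Pr_{x,y}[S_cx=S_cy]\le2^{d+3}(3/5)^\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:one} assuming Proposition~\ref{prop:short}]
Take $\ell=2d$ and define
\[F(x,y)=\bigvee_{c\in\zo^d}[\,S_cx=S_cy\,].\]
By (c), a uniform pair satisfies $F(x,y)=1$ with probability at most $8\cdot0.72^d\le1/(2n)$. On the support of each $\nu_{S_c}$ we have $F=1$. So (b) and Corollary~\ref{cor:reduction} give
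\[Q^*_{1/2-1/n}(F)\ge\frac n2-\frac n2\Ent(\theta/n)-\sqrt n.\]
The function $F$ is an OR of $n^{O(1)}$ ANDs of parity checks. For $\theta=n/\log n$, each check involves $O(\log^2n)$ bits and has an AND--OR--AND circuit. Then $F$ has depth $4$, and $\Ent(\theta/n)=O(\log\log n/\log n)$. For $\theta=\lambda n$, where $\lambda\le1/4$ is a constant with $\Ent(\lambda)\le\delta$, each check is a CNF of polynomial size. Then $F$ has depth $3$.
\end{proof}

We prove Proposition~\ref{prop:short} in three steps, following \cite{KT,DV,DPVR}. The lemmas are stated relative to a set $A$ of coordinates, because Section~\ref{sec:long} needs this generality.

\subsection{Step 1: Lists of Sparse Parities}

Let $A\subseteq[n]$ be nonempty. A \emph{list} is a family $(r_a)_{a\in\zo^\tau}$ of vectors in $\F_2^n$. It is \emph{$(A,\theta)$-balanced} if every $r_a$ is supported on $A$, and
\[\Big|\E_a(-1)^{r_a\cdot z}\Big|\le\beta\qquad\text{whenever }|z_A|>\theta.\]
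Let $\mathcal D_{A,w}$ be the distribution of the sum of $w$ independent vectors, each of which is $0$ with probability $1/2$ and is otherwise a uniformly random unit vector supported on $A$. Samples have weight at most $w$, and
\begin{equation}\label{eq:bias}
\E_{r\sim\mathcal D_{A,w}}(-1)^{r\cdot z}=\Big(1-\frac{|z_A|}{|A|}\Big)^w\in\big[0,\,e^{-w|z_A|/n}\big].
\end{equation}

\begin{lemma}\label{lem:list}
If $w\theta\ge15n\log n$, then a list of independent samples from $\mathcal D_{A,w}$ is $(A,\theta)$-balanced except with probability $2^{n+1}e^{-n^2/8}$.
\end{lemma}
\begin{proof}
For $|z_A|>\theta$, the quantity in \eqref{eq:bias} is at most $\beta/2$. By Hoeffding's inequality, the average over the list deviates from it by more than $\beta/2$ with probability at most $2\exp(-2^\tau\beta^2/8)\le2e^{-n^2/8}$. Take a union bound over $z$.
\end{proof}

\subsection{Step 2: One Output Bit}

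Let $\guess_{A,\theta}(\rho)$ be the largest probability, over measurements with outcomes $z\in\zo^A$, that measuring $\rho_x$ for a uniform $x$ gives $|z+x_A|\le\theta$. Let
\[\guess^b_{A,\theta}(\rho)=\max_\alpha\ \guess_{A,\theta}(\rho[\alpha]),\]
where the maximum is over all $b$-bit advice functions. We identify a vector $r$ with the function $x\mapsto r\cdot x$.

\begin{lemma}\label{lem:onebit}
If $(r_a)$ is $(A,\theta)$-balanced, then every ensemble $\rho$ satisfies
\[\E_a\dist(r_a;\rho)\le\tfrac12\sqrt{\beta+\guess_{A,\theta}(\rho)}.\]
\end{lemma}
\begin{proof}
We may restrict to the support of $\bar\rho$. Let $\hat\rho(r)=\E_x(-1)^{r\cdot x}\rho_x$, so that $\dist(r;\rho)=\frac12\|\hat\rho(r)\|_1$. The operators $M_{x'}=2^{-n}\bar\rho^{-1/2}\rho_{x'}\bar\rho^{-1/2}$ form a measurement. Let $x'$ be its outcome on $\rho_x$, for a uniform $x$. Since the Schatten norm $\|\bar\rho^{1/4}\|_4$ equals $1$, H\"older's inequality gives
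\[\|\hat\rho(r)\|_1^2\le\big\|\bar\rho^{-1/4}\hat\rho(r)\bar\rho^{-1/4}\big\|_2^2=\tr\big(\bar\rho^{-1/2}\hat\rho(r)\bar\rho^{-1/2}\hat\rho(r)\big)=\E_{x,x'}(-1)^{r\cdot(x+x')}.\]
Average over $r=r_a$. Pairs with $|(x+x')_A|>\theta$ contribute at most $\beta$. The remaining pairs have probability at most $\guess_{A,\theta}(\rho)$. The lemma follows by Jensen's inequality.
\end{proof}

\subsection{Step 3: Many Output Bits}

The next lemma is the weak design construction of \cite{RRV}.

\begin{lemma}\label{lem:design}
For all positive integers $K,\ell$, there are sets $I_1,\dots,I_\ell\subseteq[K\tau]$ of size $\tau$ such that $\sum_{i'<i}2^{|I_i\cap I_{i'}|}\le\ell\,e^{\tau/K}$ for every $i$.
\end{lemma}
\begin{proof}
Identify $[K\tau]$ with $[\tau]\times[K]$, and choose the sets in order as graphs of functions $[\tau]\to[K]$. For a uniformly random function, the expectation of $2^{|I_i\cap I_{i'}|}$ is $(1+1/K)^\tau\le e^{\tau/K}$ for each earlier set $I_{i'}$. Some choice does at least as well as the expectation.
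\end{proof}

\begin{lemma}\label{lem:nw}
Let $I_1,\dots,I_\ell$ be as in Lemma~\ref{lem:design}, and let $b\ge\ell e^{\tau/K}$ be an integer. For each $i\in[\ell]$, let $(r_{i,a})_a$ be an $(A,\theta)$-balanced list. For $s\in\zo^{K\tau}$, let $N_s$ be the matrix whose $i$th row is $r_{i,a}$ with $a=s_{I_i}$. Then every ensemble $\rho$ satisfies
\[\E_s\dist(N_s;\rho)\le\frac\ell2\sqrt{\beta+\guess^b_{A,\theta}(\rho)}.\]
\end{lemma}
\begin{proof}
Let $N_{s,i}$ be the $i$th row of $N_s$, and let $N_{s,<i}$ consist of the earlier rows. Replace the output bits by uniform bits one at a time, starting from the last. The triangle inequality gives
\[\dist(N_s;\rho)\le\sum_{i=1}^\ell\dist\big(N_{s,i};\rho[N_{s,<i}]\big).\]
Fix $i$, fix the bits of $s$ outside $I_i$, and let $a=s_{I_i}$ vary. For $i'<i$, the row $N_{s,i'}$ depends on only $|I_i\cap I_{i'}|$ bits of $a$. Let $\alpha(x)$ list the value of $N_{s,i'}\cdot x$ for each $i'<i$ and each setting of those bits. Then $\alpha$ has at most $b$ bits and does not depend on $a$. For each $a$, the ensemble $\rho[N_{s,<i}]$ is the image of $\rho[\alpha]$ under a channel. So the $i$th term is at most $\dist(r_{i,a};\rho[\alpha])$. Apply Lemma~\ref{lem:onebit} to $\rho[\alpha]$, and sum over $i$.
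\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:short}]
Let $w=\lceil15n\log(n)/\theta\rceil$, and draw $\ell$ independent lists from $\mathcal D_{[n],w}$. Let $S_c$ be the matrices of Lemma~\ref{lem:nw} with $K=120$. Property (a) is immediate. By Lemma~\ref{lem:list}, all of the lists are $([n],\theta)$-balanced with probability $1-o(1)$.

For (b), note that $e^{\tau/120}=O(n^{0.37})$, so we may take $b=\lfloor\sqrt n\rfloor$. Let $\rho$ be $\Delta$-bounded, and let $\alpha$ be a $b$-bit advice function. Then $\rho[\alpha]_x\preceq2^{\Delta+b}\sigma'$ for some density operator $\sigma'$. Any measurement $(M_z)$ therefore guesses $x$ to within distance $\theta$ with probability at most
\[2^{-n}\sum_z\ \sum_{x:\,|x+z|\le\theta}2^{\Delta+b}\tr(M_z\sigma')=2^{\Delta+b-n}\Vol(\theta)\le2^{-\sqrt n}\le\beta.\]
Lemma~\ref{lem:nw} now bounds the error of the extractor by $(\ell/2)\sqrt{2\beta}\le n^{-6}$.

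For (c), fix $c$. The rows of $S_c$ are independent samples from $\mathcal D_{[n],w}$. If $|z|>\theta$, then $\Pr[S_cz=0]\le(3/5)^\ell$ by \eqref{eq:bias}. The fraction of $z$ with $|z|\le\theta$ is $2^{-\Omega(n)}\le(3/5)^\ell$. So the sum in (c) has expectation at most $2^{d+1}(3/5)^\ell$. By Markov's inequality, (c) holds with probability at least $3/4$. Hence some choice of lists satisfies all three properties.
\end{proof}

\section{Local Extractors with Almost Exclusive Tests}\label{sec:long}

We derive Theorem~\ref{thm:two} from the following statement. Its implicit constants may depend on $\delta$, except for the depth in (P4).

\begin{theorem}\label{thm:long}
For every constant $\delta\in(0,1/4]$, there is a constant $t$ with the following property. There are functions $h_j,g_j$ on $\zo^n$, indexed by a set $J$ of size $n^{O(1)}$, such that
\[T_j(x,y):=[\,h_j(x)=h_j(y)\,]-[\,g_j(x)=g_j(y)\,]\]
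takes values in $\zo$, and:
\begin{enumerate}
\item[(P1)] $(h_j)_{j\in J}$ is a $((1-2\delta)n,\,2n^{-6})$-extractor.
\item[(P2)] $\sum_jT_j(x,y)\le t$ for all $x,y$.
\item[(P3)] $\sum_j\Pr_{x,y}[T_j=1]\le1/(2n)$, and $\Pr_{\nu_{h_j}}[T_j=0]\le1/(2n)$ for every $j$.
\item[(P4)] Each $T_j$ has a circuit of size $n^{O(1)}$ whose depth is an absolute constant.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:two} assuming Theorem~\ref{thm:long}]
We may assume $\delta\le1/4$. Let $F=\bigvee_jT_j$. It lies in AC$^0$ by (P4). The communication bound follows from (P1), (P3), and Corollary~\ref{cor:reduction}.

For the approximate rank, let $V=\sum_jT_j$ and $\phi(v)=1-\prod_{i=1}^t(1-v/i)$. By (P2), $F=\phi(V)$ entrywise. By continuity, there is a constant $\gamma>0$ such that $|\phi(v')-\phi(v)|\le1/3$ whenever $v\in\{0,\dots,t\}$ and $|v'-v|\le\gamma$. Put $\eps=\gamma/(2|J|)$.

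There are $2^n$ unit vectors in dimension $O(n/\eps^2)$ whose pairwise inner products are at most $\eps$ in absolute value; normalized random sign vectors suffice, by Hoeffding's inequality. So for any function $g$ on $\zo^n$, the matrix $[\,g(x)=g(y)\,]$ is entrywise within $\eps$ of a matrix of rank $O(n/\eps^2)$. Summing $2|J|$ such matrices with signs gives a matrix $\tilde V$ of rank $n^{O(1)}$ that is entrywise within $\gamma$ of $V$. Applying $\phi$ entrywise to $\tilde V$ gives a matrix within $1/3$ of $F$. Its rank is at most $(1+\rank\tilde V)^t=n^{O(1)}$.
\end{proof}

The proof of Theorem~\ref{thm:long} has four steps. Step 1 defines the sampled sets and states the sampling lemma. Step 2 builds a second extractor on each sampled set, and shows that few of its matrices annihilate any given vector. Step 3 composes the two extractors. Step 4 verifies the remaining properties. The sampling lemma is proved in Section~\ref{sec:sampling}.

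\subsection{Step 1: Sampling Coordinates}
We fix the following parameters. All but the last line are constants depending only on $\delta$.
\begin{itemize}
\item $D=\lceil1/\delta\rceil$.
\item $R$ is an integer with $(De^{-R/D})^{\delta/2}\le1/4$.
\item $\lambda\in(0,1/D]$ satisfies $R\,(2\Ent(\lambda)+\lambda)\le\delta/2$.
\item $B=\lceil28R\log n\rceil+1$, \ $\theta=\lambda n$, \ $b=\lfloor\lambda n\rfloor$, \ and $L=\lfloor\lambda n/3\rfloor$.
\end{itemize}
Partition $[n]$ into $BD$ \emph{cells} whose sizes differ by at most $1$, and arrange them in $B$ \emph{groups} of $D$ cells. For $f\in[D]^B$, let $A_f$ be the union, over $k\in[B]$, of the $f_k$th cell of the $k$th group. There are $D^B=n^{O(1)}$ such sets, and
\begin{equation}\label{eq:size}
n/D-B\le|A_f|\le n/D+B.
\end{equation}

\begin{lemma}\label{lem:sampling}
If $\rho$ is $(1-2\delta)n$-bounded, then $\E_f\guess^b_{A_f,\theta}(\rho)\le\beta$.
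\end{lemma}

\subsection{Step 2: The Second Extractor}
Let $d=120\tau$ and $J=[D]^B\times\zo^d$. For $j=(f,c)\in J$, write $A_j=A_f$. Take sets $I_1,\dots,I_L\subseteq[\tau^2]$ from Lemma~\ref{lem:design} with $K=\tau$, and note that $eL\le b$.

Let $w=\lceil\log^3n\rceil$. For each $j\in J$ and $i\in[L]$, independently draw a list $(r_{j,i,a})_a$ from $\mathcal D_{A_j,w}$. For $s\in\zo^{\tau^2}$, let $N_{j,s}$ be the $L\times n$ matrix whose $i$th row is $r_{j,i,a}$ with $a=s_{I_i}$. The vector $N_{j,s}x$ depends only on $x_{A_j}$.

\begin{lemma}\label{lem:exclusive}
Let $t=\lceil16/\lambda\rceil$. With probability $1-o(1)$, both of the following hold.
\begin{enumerate}
\item[(i)] Every list $(r_{j,i,a})_a$ is $(A_j,\theta)$-balanced.
\item[(ii)] For every $z\in\F_2^n$, fewer than $t$ indices $j$ satisfy both $z_{A_j}\ne0$ and $N_{j,s}z=0$ for some $s$.
\end{enumerate}
\end{lemma}
\begin{proof}
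Part (i) follows from Lemma~\ref{lem:list} and a union bound over polynomially many lists.

For (ii), fix $j,s,z$ and let $k=|z_{A_j}|$. The rows of $N_{j,s}$ are independent samples from $\mathcal D_{A_j,w}$. We have $(1+e^{-y})/2\le e^{-\min(y,1)/4}$ for all $y\ge0$, and $L\ge\lambda n/4$. So \eqref{eq:bias} gives
\begin{equation}\label{eq:kernel}
\Pr[N_{j,s}z=0]\le\Big(\frac{1+e^{-wk/n}}2\Big)^L\le\exp\Big(-\frac\lambda{16}\min(wk,n)\Big).
\end{equation}

First consider $1\le k\le n/w$. There are at most $n^k$ possibilities for $z_{A_j}$. So the probability that $N_{j,s}z=0$ for some $j,s,z$ in this range is at most
\[|J|\,2^{\tau^2}\sum_{k\ge1}n^ke^{-\lambda wk/16}=o(1),\]
because $\tau^2=O(\log^2n)$ and $w\ge\log^3n$.

Next fix $z$, together with $t$ distinct indices $j$ having $|z_{A_j}|>n/w$, and a seed $s$ for each of them. The matrices for distinct $j$ are independent. By \eqref{eq:kernel}, all $t$ of them annihilate $z$ with probability at most $e^{-\lambda tn/16}\le e^{-n}$. There are at most $2^n(|J|2^{\tau^2})^t=2^{n+o(n)}$ such choices, so a union bound completes the proof.
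\end{proof}

From now on, we fix lists satisfying (i) and (ii).

\subsection{Step 3: Composing the Two Extractors}
Let $(S_c)_{c\in\zo^d}$ be the family of Proposition~\ref{prop:short}, with output length $\ell=\tau^2$ and with $n/\log n$ as its distance parameter. It is an $(n-o(n),n^{-6})$-extractor, and its rows have weight $O(\log^2n)$. For $j=(f,c)$, define
\[h_j(x)=\big(S_cx,\ N_{j,S_cx}\,x\big),\qquad g_j(x)=\big(S_cx,\ x_{A_f}\big).\]
The value $h_j(x)$ is a function of $g_j(x)$. Hence $T_j$ takes values in $\zo$, and
\begin{equation}\label{eq:T}
T_j(x,y)=1\iff S_cx=S_cy,\quad x_{A_f}\ne y_{A_f},\quad\text{and}\quad N_{j,S_cx}(x+y)=0.
\end{equation}

\begin{proof}[Proof of (P1)]
Let $\rho$ be $(1-2\delta)n$-bounded, and let $\rho^f$ denote $\rho$ with the advice $x_{A_f}$ appended. Fix $j=(f,c)$, and consider the joint state of the triple $(S_cx,\,x_{A_f},\,\rho_x)$. Replacing its first component by an independent uniform string $s$ changes the state by $\dist(S_c;\rho^f)$ in trace distance. Now apply the channel that maps $(s,x_{A_f})$ to $(s,N_{j,s}x)$. The triangle inequality gives
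\[\dist(h_j;\rho)\le\dist(S_c;\rho^f)+\E_s\dist(N_{j,s};\rho).\]
By \eqref{eq:size}, $\rho^f$ is $((1-\delta)n+B)$-bounded. So for each $f$, the first term averages to at most $n^{-6}$ over $c$. By Lemma~\ref{lem:nw}, the second term is at most $(L/2)\big(\beta+\guess^b_{A_f,\theta}(\rho)\big)^{1/2}$. By Jensen's inequality and Lemma~\ref{lem:sampling}, this averages to at most $(n/2)\sqrt{2\beta}\le n^{-6}$ over $f$.
\end{proof}

\subsection{Step 4: The Remaining Properties}

\begin{proof}[Proof of (P2), (P3), and (P4)]
Property (P2) follows from \eqref{eq:T} and Lemma~\ref{lem:exclusive}(ii), applied to $z=x+y$.

For the first part of (P3), Proposition~\ref{prop:short}(c) gives
\[\sum_j\Pr_{x,y}[T_j=1]\le D^B\,2^{d+3}(3/5)^{\tau^2}=n^{-\omega(1)}.\]
For the second part, note that on the support of $\nu_{h_j}$ we have $T_j=0$ only if $x_{A_j}=y_{A_j}$. At most $2^{n-|A_j|}$ strings $y$ agree with $x$ on $A_j$, and $h_j$ takes at most $2^{\tau^2+L}$ values. Therefore
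\[\Pr_{\nu_{h_j}}[T_j=0]\le\E_x\frac{2^{n-|A_j|}}{|h_j^{-1}(h_j(x))|}\le2^{\tau^2+L-|A_j|}=2^{-\Omega(n)},\]
where we used \eqref{eq:size} and $L\le n/(3D)$.

For (P4), write the last condition in \eqref{eq:T} as
\[\bigwedge_{i\in[L]}\ \bigwedge_{a\in\zo^\tau}\Big(\big[(S_cx)_{I_i}\ne a\big]\ \vee\ \big[r_{j,i,a}\cdot(x+y)=0\big]\Big).\]
Then \eqref{eq:T} is a constant-depth formula of polynomial size whose inputs are parities of $O(\log^3n)$ bits of $x$ and $y$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sampling}}\label{sec:sampling}

The idea is that a measurement which guesses $x_{A_f}$ for a random $f$ can be repeated $R$ times on the same state. The repetitions together guess most of $x$, which a bounded ensemble does not allow. The inequality used for the repetition, \eqref{eq:lower} below, comes from quantum rewinding \cite{Unruh,DFMS}.

\begin{proof}
For each $f$, choose a $b$-bit advice function $\alpha_f$ and a measurement that together attain $\guess^b_{A_f,\theta}(\rho)$. For each value $a\in\zo^b$ of the advice, this gives a measurement on the space of $\rho_x$. By Naimark's theorem, after appending to every $\rho_x$ a single common ancilla in a fixed state, we may take all of these measurements to be projective. Denote them by $(P^{f,a}_z)_{z\in\zo^{A_f}}$. The ancilla does not affect boundedness, so $\rho_x\preceq2^{(1-2\delta)n}\sigma$ for some density operator $\sigma$. Define
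\[P_f(x)=\sum_{z:\ |z+x_{A_f}|\le\theta}P^{f,\alpha_f(x)}_z,\qquad\bar P(x)=\E_fP_f(x).\]
Each $P_f(x)$ is a projector, and the quantity to be bounded is $\pi=\E_x\tr(\rho_x\bar P(x))$.

For $\mathbf f=(f^1,\dots,f^R)$, let
\[W(\mathbf f)=\E_x\big\|P_{f^R}(x)\cdots P_{f^1}(x)\,\rho_x^{1/2}\big\|_2^2\ \in[0,1].\]

\paragraph{A lower bound on the average of $W$.}
For independent uniform $f^1,\dots,f^R$, the product of projectors has expectation $\bar P(x)^R$. By convexity of the squared norm, followed by Jensen's inequality,
\begin{equation}\label{eq:lower}
\E_{\mathbf f}W(\mathbf f)\ge\E_x\big\|\bar P(x)^R\rho_x^{1/2}\big\|_2^2=\E_x\tr\big(\rho_x\bar P(x)^{2R}\big)\ge\pi^{2R}.
\end{equation}

\paragraph{Most tuples cover most coordinates.}
Call $\mathbf f$ \emph{covering} if at most $\delta n$ coordinates lie outside $A_{f^1}\cup\dots\cup A_{f^R}$. A given group contains an unselected cell with probability at most $De^{-R/D}$, and these events are independent across groups. The probability that this happens in more than $\delta B/2$ groups is at most
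\[2^B(De^{-R/D})^{\delta B/2}\le2^{-B}.\]
Each group has at most $n/B+D$ coordinates. So $\mathbf f$ is covering except with probability $2^{-B}$.

\paragraph{An upper bound on $W$ for covering tuples.}
Fix a covering $\mathbf f$. For advice strings $\mathbf a=(a^1,\dots,a^R)$ and outcomes $\mathbf z=(z^1,\dots,z^R)$, let
\[\Lambda_{\mathbf a,\mathbf z}=P^{f^R,a^R}_{z^R}\cdots P^{f^1,a^1}_{z^1},\qquad\omega(\mathbf a,\mathbf z)=\tr\big(\Lambda_{\mathbf a,\mathbf z}\,\sigma\,\Lambda_{\mathbf a,\mathbf z}^\dagger\big).\]
For each $\mathbf a$, the numbers $\omega(\mathbf a,\mathbf z)$ are the outcome probabilities of $R$ successive measurements on $\sigma$. Hence $\sum_{\mathbf z}\omega(\mathbf a,\mathbf z)=1$.

Write $\mathbf z\sim x$ if $z^i$ is within distance $\theta$ of the restriction of $x$ to $A_{f^i}$ for every $i$. Let $\mathbf a(x)=(\alpha_{f^1}(x),\dots,\alpha_{f^R}(x))$. The product of projectors in $W(\mathbf f)$ equals $\sum_{\mathbf z\sim x}\Lambda_{\mathbf a(x),\mathbf z}$, a sum of at most $\Vol(\theta)^R$ terms. By the Cauchy--Schwarz inequality and the bound on $\rho_x$,
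\[W(\mathbf f)\le\Vol(\theta)^R\cdot2^{(1-2\delta)n}\cdot2^{-n}\sum_x\sum_{\mathbf z\sim x}\omega(\mathbf a(x),\mathbf z).\]
Since $\mathbf f$ is covering, each $\mathbf z$ satisfies $\mathbf z\sim x$ for at most $\Vol(\theta)^R\,2^{\delta n}$ strings $x$. There are $2^{Rb}$ choices of $\mathbf a$. So the double sum is at most $2^{Rb}\Vol(\theta)^R2^{\delta n}$, and
\[W(\mathbf f)\le2^{-\delta n}\,2^{Rb}\Vol(\theta)^{2R}\le2^{-\delta n+R(\lambda+2\Ent(\lambda))n}\le2^{-\delta n/2}.\]

Combining the three parts gives $\pi^{2R}\le2^{-B}+2^{-\delta n/2}\le n^{-28R}$. Hence $\pi\le n^{-14}=\beta$.
\end{proof}

This completes the proofs of Theorems~\ref{thm:long} and~\ref{thm:two}.

\section{Applications}\label{sec:apps}

\subsection{The Log-Approximate-Rank Conjectures}

Let $R_{1/3}(F)$ denote public-coin randomized communication complexity. Entanglement can simulate public coins, so $Q^*_{1/3}(F)=O(R_{1/3}(F))$. Theorem~\ref{thm:two} therefore has the following consequence.

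\begin{corollary}
There is a function $F\colon\zo^n\times\zo^n\to\zo$ in AC$^0$ with $\log\rank_{1/3}(F)=O(\log n)$, for which $Q^*_{1/3}(F)$ and $R_{1/3}(F)$ are both $\Theta(n)$.
\end{corollary}

The logarithmic bound is best possible. Suppose that $F$ has approximate rank $k$. Distinct rows of $F$ are approximated by vectors that lie in a $k$-dimensional space, have $\ell_\infty$-norm at most $4/3$, and are at $\ell_\infty$-distance at least $1/3$ from each other. By comparing volumes, there are at most $9^k$ of them. So Alice can send her row in $O(k)$ bits, and linear communication forces $k=\Omega(n)$.

\subsection{Nondeterministic versus Quantum Communication}

\begin{corollary}
There is a function $F\colon\zo^n\times\zo^n\to\zo$ in AC$^0$ with nondeterministic communication complexity $O(\log n)$ and $Q^*_{1/3}(F)=n/2-o(n)$.
\end{corollary}
\begin{proof}
Take the depth-$4$ function from the proof of Theorem~\ref{thm:one}. The parties guess $c$ and the common value of $S_cx$ and $S_cy$. This takes $3d=O(\log n)$ bits, and each party checks the guess against its own input.
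\end{proof}

\section{Future Directions}\label{sec:future}

\subsection{Approximate Degree}
The question of Bun and Thaler \cite{BT}, whether some function in AC$^0$ has approximate degree $\Omega(n)$, is still open. So are the corresponding questions about approximate rank, discrepancy, and sign-rank $2^{\Omega(n)}$. Theorem~\ref{thm:reduction} uses the order in which the messages of a protocol are sent, and a low-rank matrix has no such order. Theorem~\ref{thm:two} shows that this difference is real: the conclusion of Theorem~\ref{thm:reduction} is false for general bounded matrices of low rank. A solution will need to use more about the tests than the extractor property.

\subsection{Stronger Communication Bounds}
Our circuits are randomly sampled, and we would like explicit ones, particularly for Theorem~\ref{thm:two}. We also do not know whether polynomial approximate rank is compatible with $n/2-o(n)$ qubits, since our exponent grows as $\delta$ shrinks. Finally, for three or more parties in the number-on-the-forehead model, the best bounded-error lower bounds for AC$^0$ still come from approximate degree \cite{dnf}. Our argument relies on each party's view being nearly independent of the other party's hash value, and we do not know a substitute for this when the views overlap.

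\end{document}
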